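\documentclass[11pt,leqno]{article}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=(\alph*),ref=(\alph*)}
\titleformat{\section}{\normalfont\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\Gd}{\check{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cX}{\mathcal{X}}
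\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Per}{\mathcal{P}_H}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\git}{/\!\!/}

\begin{document}
\title{On the Langlands parameters of cusp forms\\ with a nonzero spherical period}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a reductive spherical subgroup of a semisimple group $G$ over a global function field, both split and obtained by good reduction. We prove that a cusp form of any level with a nonzero $H$-period has a Langlands parameter which factors through the dual group of $G/H$ and its Arthur $SL_2$, as predicted by Sakellaridis and Venkatesh. Special cycles on shtukas confine the parameter to a subgroup defined by the affine Grassmannian. We compute that subgroup by commuting hyperbolic localization with nearby cycles along horospherical degenerations.
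\end{abstract}

\section{Introduction}

\subsection{Notation.}
Let $C$ be a smooth projective geometrically connected curve over $\Fq$, with function field $F$, ring of adeles $\mathbb{A}_F$ and Weil group $W_F$. We fix a prime $\ell\nmid q$ and an isomorphism of $\kk=\overline{\mathbb{Q}}_\ell$ with $\CC$. This fixes a square root of $q$, and hence of the cyclotomic character $|\cdot|$ of $W_F$. Sheaves have coefficients in $\kk$. Cohomology and morphisms of sheaves are computed over an algebraic closure of the ground field.

Let $G$ be a split connected reductive group with a Borel subgroup $B$ and a maximal torus $T\subset B$. We write $W$ for the Weyl group, $\Lambda$ for the cocharacter lattice, $2\rho$ for the sum of the positive roots, and $\Gd\supset\check T$ for the dual group over $\kk$. Put $\Gd^+=\Gd\times\Gm$, and let $v$ be the projection to the second factor. Let $O\subset K$ be the rings of power series and of Laurent series in $t$, and let $\Gr_G=G(K)/G(O)$. The geometric Satake equivalence \cite{MV} attaches to a representation $V$ of $\Gd$ a perverse sheaf $\IC_V$ on $\Gr_G$. Intersection complexes are twisted so as to have weight zero.

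\subsection{Background and the main result.}\label{ss:intro}
Assume that $G$ is semisimple. For a finite subscheme $N\subset C$, let $K_N\subset G(\mathbb{A}_F)$ be the principal congruence subgroup. V.~Lafforgue \cite{Laf} constructed a decomposition of the space of cusp forms
\[
C_c^{\mathrm{cusp}}\big(G(F)\backslash G(\mathbb{A}_F)/K_N,\kk\big)=\bigoplus_\varphi\mathfrak{H}_\varphi ,
\]
indexed by conjugacy classes of semisimple Langlands parameters $\varphi\colon W_F\to\Gd$. For a connected reductive subgroup $H\subset G$, the \emph{period} of a cusp form $f$ is
\[
\Per(f)=\int_{H(F)\backslash H(\mathbb{A}_F)}f(h)\,dh .
\]

We consider pairs $H\subset G$ of the following kind. Both are split reductive group schemes over a discrete valuation ring $\mathfrak{o}\subset\CC$ with residue field $\Fq$, the subgroup $H$ is closed, and the complex variety $X=G/H$ is spherical. Every connected reductive spherical subgroup of a complex semisimple group has such a model in all but finitely many characteristics. Following Sakellaridis and Venkatesh \cite{SV}, Knop and Schalke \cite{KS} attach to $X$ a Levi subgroup $L\subset G$, a connected reductive subgroup $\Gd_X\subset\Gd$, and a homomorphism $SL_2\to\Gd$ which commutes with $\Gd_X$ and restricts to $2\rho_L$ on the diagonal torus.

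A basic conjecture of the relative Langlands program says that forms with a nonzero period come from $\Gd_X$; see \cite[Sections 1 and 17]{SV} and, for function fields, \cite{BZSV}. We prove this conjecture for the pairs above, on the level of parameters.

\begin{theorem}[Corollary \ref{cor:main}]\label{thm:intro}
Suppose that $\Per(f)\neq0$ for some $f\in\mathfrak{H}_\varphi$. Then, after conjugating $\varphi$, there is a continuous homomorphism $\varphi_X\colon W_F\to\Gd_X$ such that
\[
\varphi(\gamma)=\varphi_X(\gamma)\cdot2\rho_L\big(|\gamma|^{1/2}\big)\qquad\text{for all }\gamma\in W_F .
\]
\end{theorem}

The level is arbitrary, and $X$ need not be symmetric or wavefront. For example, a cusp form on $E_6$ with a nonzero period over the subgroup of type $A_5A_1$ has its parameter in $F_4$. A cusp form on $E_8$ with a nonzero period over the subgroup of type $E_7A_1$ has its parameter in $F_4\times SL_2$. We say nothing about the converse implication, which should involve special values of $L$-functions.

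The proof has two parts. The restriction of the Satake sheaves to $\Gr_H$ defines a commutative algebra $\sA$, and $\Gd^+$ has a unique closed orbit $\Gd^+/\sS$ in $\Spec\sA$. In the first part we use special cycles on shtukas to show that $(\varphi,|\cdot|^{-1/2})$ is conjugate into $\sS$. This holds for every split connected reductive $H$. In the second part we compute $\sS$. The representations of $\sS$ correspond to intersection complexes on a model of the loop space of $X$, and their characters can be read from the nearby cycles along a horospherical degeneration of $X$. Since hyperbolic localization commutes with nearby cycles, suitable stalks do not change under the degeneration. The degree bound on the stalks of an intersection complex then determines the Weyl chamber of $\sS$.

\subsection{Relation to other works.}
Statements like Theorem \ref{thm:intro} are known for many individual pairs, mostly over number fields, by methods particular to the pair; see for example \cite{FJ}, \cite{JR}, \cite{AGR}. We know of no earlier proof for general pairs.

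The method of Section \ref{sec:hyp} is that of Gonin, Ionov and Tolmachov \cite{GIT}. They compute the nearby cycles of character sheaves along the Vinberg degeneration, studied earlier in \cite{CYD}, by applying hyperbolic localization for a family of twisted $\Gm$-actions. We use one twisted loop rotation for each stratum, and we also let the direction of the degeneration depend on the stratum. Nearby cycles on related spaces are studied in \cite{GN}, \cite{Che}, \cite{SW}. Theorem \ref{thm:stalk} is a geometric counterpart of formulas of Sakellaridis \cite{Sak}. Our slices are versions of Zastava spaces, and for symmetric varieties conical slices appear in \cite{CY}. The use of Weierstrass division in the appendix follows \cite{Dri}.

The algebra $\sA$ comes from \cite{BFN}. It is the Plancherel algebra of \cite{BZSV}, whose local conjecture predicts Theorem \ref{thm:local}. The proof of that theorem uses the results of Gaitsgory and Nadler \cite{GN}, but not their Conjecture 7.3.2. That conjecture was proved for symmetric varieties in \cite{CN}, and Proposition \ref{prop:chamber} supplies the case that we need. Our cycles generalize the Heegner--Drinfeld cycles of \cite{YZ}. Cycles attached to elements of the Plancherel algebra are used in \cite{LW} to study derivatives of $L$-functions.

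\section{Setup and the statement of the main results}

\subsection{The algebra of a subgroup.}\label{ss:algebra}
Let $H\subset G$ be split connected reductive groups over $\Fq$ or $\CC$. The map $i\colon\Gr_H\to\Gr_G$ is a closed embedding. Let $\omega$ be the dualizing complex of $\Gr_H$, and put
\[
D^k(V)=\Hom_{H(O)}\big(i^*\IC_V,\omega[k]\big),
\]
where morphisms are taken in the equivariant derived category. The product of $a\in D^k(V)$ and $a'\in D^{k'}(V')$ is the composition
\begin{equation}\label{eq:product}
i^*(\IC_V*\IC_{V'})\to i^*\IC_V*i^*\IC_{V'}\xrightarrow{a*a'}\omega*\omega[k+k']\to\omega[k+k'].
\end{equation}
The first arrow is restriction to the convolution variety of $H$, and the last one is the trace. Thus $D^k(V)=\Hom_{\Gd}(V,\sA^k)$ for a graded $\Gd$-algebra $\sA$. This algebra is the equivariant cohomology of the $!$-restriction of the regular sheaf to $\Gr_H$, and it is commutative \cite[Section 5]{BFN}. We let $\Gm$ act on $\sA^k$ by $v^k$, so that $\sA$ becomes a $\Gd^+$-algebra.

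\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item\label{it:parity} If $V$ is irreducible of highest weight $\lambda$, then $D^k(V)=0$ unless $k\equiv\langle2\rho,\lambda\rangle\bmod 2$. For every $V$, the space $D^k(V)$ is finite-dimensional and maps onto the dual of $H^{-k}(\Gr_H,i^*\IC_V)$.
\item\label{it:frob} Over $\Fq$, the geometric Frobenius acts on $D^k(V)$ by $q^{k/2}$.
\item\label{it:spec} If $H$ is a closed split reductive subgroup scheme of $G$ over $\mathfrak{o}$, the $\Gd^+$-algebras attached to the fibers over $\Fq$ and over $\CC$ are isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an Iwahori subgroup of $H(O)$ which lies in one of $G(O)$. Its orbits pave $\Gr_H$ by affine spaces. On each of them the cohomology sheaves of $\IC_V$ are constant and lie in degrees of one parity. So the spectral sequences of the paving and of equivariant cohomology degenerate, which gives \ref{it:parity}.

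By \cite{dCHL}, a twist of $\IC_V$ is a summand over $\Fq$ of the direct image of the constant sheaf under a Bott--Samelson map, and the fibers of this map are paved by affine spaces. The preimage of $\Gr_H$ is then paved as well. Its Borel--Moore homology, equivariant for a maximal torus of $H$, is generated by classes of cycles defined over $\Fq$. This gives \ref{it:frob}.

The Satake sheaves and their convolutions are defined over $\mathfrak{o}$, compatibly with base change, and are Tate along the cells \cite{CHS}. Hence the groups $D^k(V)$ form lisse sheaves on $\Spec\mathfrak{o}$, and specialization respects \eqref{eq:product}.
\end{proof}

We have $\sA^{\Gd}=H^*(BH)$, so $\sA^{\Gd^+}=\kk$. Let $\sA'\subset\sA$ be a finitely generated $\Gd^+$-stable subalgebra. Then $\Spec\sA'$ has exactly one closed orbit. Its stabilizer is reductive, and by Luna's slice theorem \cite{Lu73} every other stabilizer is conjugate into it. As $\sA'$ grows, these reductive groups decrease up to conjugacy, so they are eventually constant. We denote the limit by
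\[
\sS\subset\Gd^+ .
\]
From that stage on the transition maps identify the closed orbits. We obtain an ideal $\mathfrak{m}\subset\sA$ with $\sA/\mathfrak{m}=\kk[\Gd^+/\sS]$, which contains every proper stable ideal. In particular it contains $H^{>0}(BH)$. Hence $\Gd$ is transitive on $\Gd^+/\sS$, and $v\colon\sS\to\Gm$ is surjective.

\subsection{Spherical varieties.}\label{ss:spherical}
Let now $G$ be a complex connected reductive group, and let $X=G/H$ be spherical, with $H$ connected and reductive. We recall some notions from \cite{Kn91} and \cite{KS}. Write
\[
\CC[X]=\bigoplus_{\chi\in\Gamma}E_\chi ,
\]
where $E_\chi$ is irreducible of highest weight $\chi$. Let $\Xi$ be the lattice generated by $\Gamma$. It is the character lattice of a quotient $A$ of $T$. We denote the map of cocharacter lattices $\Lambda\to\Lambda_A$ by $\mu\mapsto\bar\mu$, and its image by $\bar\Lambda$. Let $\check A\subset\check T$ be the subtorus with character lattice $\bar\Lambda$. For $\eta,\theta\in\Lambda_A$ we write $\eta\le\theta$ if $\langle\chi,\theta-\eta\rangle\geq0$ for all $\chi\in\Gamma$. Let $P=LU$ be the standard parabolic subgroup whose Levi factor has as its roots those orthogonal to $\Xi$.

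Let $\cV\subset\Lambda_A\otimes\mathbb{R}$ be the cone on which $\chi+\chi'-\chi''$ is nonnegative whenever $E_{\chi''}\subset E_\chi E_{\chi'}$. It is the negative of the valuation cone, and it contains $\bar\lambda$ for all dominant $\lambda$. Its facets are given by inequalities $\sigma\geq0$, where $\sigma$ runs over the set $\Sigma$ of \emph{spherical roots}. We normalize them to be primitive in the root lattice. Distinct spherical roots have nonpositive scalar product. Each $\sigma\in\Sigma$ has one or two \emph{associated roots}, which are combinations of the simple roots in its support. If $\sigma$ is a root, the associated root is $\sigma$. Otherwise they are two orthogonal roots with sum $\sigma$ whose coroots agree on $\Xi$; they are listed in Subsection \ref{ss:roots}.

By \cite[Section 7]{KS}, there is a connected reductive subgroup $\Gd_X\subset\Gd$, unique up to conjugation by $\check T$, with the following properties. It has $\check A$ as a maximal torus, and $\Sigma$ as its set of simple coroots. The simple root space corresponding to $\sigma$ lies in $\bigoplus_\beta\check{\mathfrak g}_{\beta^\vee}$, where $\beta$ runs over the roots associated to $\sigma$. The group $\Gd_X$ commutes with the cocharacter $2\rho_L$.

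\subsection{Main results.}

\begin{theorem}\label{thm:global}
Let $G$ be split semisimple over $\Fq$, and let $H\subset G$ be any split connected reductive subgroup. If $\Per$ is nonzero on $\mathfrak{H}_\varphi$, then the homomorphism $(\varphi,|\cdot|^{-1/2})\colon W_F\to\Gd^+$ is conjugate into $\sS$.
\end{theorem}

\begin{theorem}\label{thm:local}
In the setting of Subsection \ref{ss:spherical}, the group $\sS$ is conjugate to
\[
\big\{\big(g\cdot2\rho_L(z)^{-1},z\big)\ :\ g\in\Gd_X,\ z\in\Gm\big\}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For a pair $H\subset G$ as in Subsection \ref{ss:intro}, if $\Per$ is nonzero on $\mathfrak{H}_\varphi$, then a conjugate of $\varphi$ satisfies $\varphi(\gamma)\in\Gd_X\cdot2\rho_L(|\gamma|^{1/2})$ for all $\gamma$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:algebra}\ref{it:spec}, the groups $\sS$ in the two theorems agree.
\end{proof}

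Theorem \ref{thm:global} is proved in Subsection \ref{ss:periods}, which depends only on Subsection \ref{ss:algebra}. Until then we work over $\CC$, in the setting of Subsection \ref{ss:spherical}.

\section{Hyperbolic localization}\label{sec:hyp}

All complexes in this section underlie complexes of mixed Hodge modules \cite{Sai}, with a formal square root of the Tate twist adjoined. For a complex $M$ of mixed Hodge structures put
\[
[M]=\sum_{i,w}(-1)^{i+w}\dim\operatorname{gr}^W_wH^i(M)\,v^w .
\]
This is additive and multiplicative. If $M$ is pure of weight zero, it is the Poincar\'e polynomial. We write $\psi$ for the full nearby cycles functor.

\subsection{Hyperbolic localization and nearby cycles.}
For a $\Gm$-action on an affine variety, let $i_\pm$ be the inclusions of the attracting and repelling loci, and let $p_\pm$ be their projections to the fixed locus. Braden's theorem \cite{Bra} says that $p_{+!}i_+^*\simeq p_{-*}i_-^!$ on equivariant complexes. By \cite[Proposition 5.4.1]{Nak} and \cite[Theorem 3.3]{Ric}, this functor commutes with nearby cycles along an invariant function. We also need to allow a function of positive weight.

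\begin{lemma}\label{lem:hyp}
Let $\Gm$ act on a vector space $E$ with negative weights, and on $\Aone$ with weight $c\geq0$. Let $Y\subset E\times\Aone$ be a closed stable subscheme which contains the zero section $e\colon\Aone\to E\times\Aone$, and let $s\colon Y\to\Aone$ be the projection. For an equivariant complex $\F$ on $Y\setminus s^{-1}(0)$, the natural map
\[
(\psi\F)_{e(0)}\to\psi(e^*\F)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
The attracting locus is the zero section. If $c=0$, it is also the fixed locus. Hyperbolic localization is then $e^*$, and it commutes with $\psi$.

Let $c>0$. The fixed locus is a point and the repelling locus is $s^{-1}(0)$. Let $j$ denote the inclusion of the locus $s\neq0$, in $Y$ or in $\Aone$. Let $\mathcal L$ be a rank one local system of finite order on $\Aone\setminus0$. The complex $j_*(\F\otimes s^*\mathcal L)$ is equivariant for a finite cover of $\Gm$, and its $!$-restriction to the repelling locus is zero. By Braden's theorem, the source of
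\[
e^*j_*(\F\otimes s^*\mathcal L)\to j_*(e^*\F\otimes\mathcal L)
\]
has no cohomology with compact supports. The same argument on $\Aone$ applies to the target. The cone is supported at the origin, so it is zero. The stalks at the origin are the derived invariants of the monodromy, twisted by $\mathcal L$, on the two complexes in the statement. So no root of unity is an eigenvalue of the monodromy on the cone of the map in the statement. The monodromy is quasi-unipotent, and therefore this cone is zero.
\end{proof}

\subsection{Horospherical degenerations.}
Let $\xi\in\Lambda_A$ lie in the interior of $\cV$. Put $\tilde E_\chi=s^{\langle\chi,\xi\rangle}E_\chi\subset\CC[X][s^{\pm1}]$ and
\[
\cX=\Spec\bigoplus_{\chi\in\Gamma}\CC[s]\,\tilde E_\chi\longrightarrow\Aone .
\]
Over $\Gm$ this family is $X\times\Gm$. Choose highest weight vectors of the $E_\chi$, multiplicatively in $\chi$, and let $b_\chi\in\tilde E_\chi$ be the corresponding functions. Fix $\chi_1\in\Gamma$ in the interior of the cone spanned by $\Gamma$. Put $b=b_{\chi_1}$ and $\cX^\circ=\{b\neq0\}$.

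By the local structure theorem \cite[Theorem 2.3]{Kn94}, the variety $\cX^\circ$ is the product of $U$ and the slice defined by the equations $\zeta b=0$, $\zeta\in\mathfrak u^-$. The ratios $\zeta b/b$ are coordinates on the factor $U$. The functions on the slice are $\CC[\cX]^U[b^{-1}]$. Thus
\[
\cX^\circ=U\times A\times\Aone,\qquad b_\chi(u,a,s)=\chi(a)^{-1}.
\]
The torus $T$ acts by conjugation on $U$ and by translation on $A$. The action of $\Gm$ on the second factor of $X\times\Gm$ extends to $\cX$, and is given by
\[
\mathsf d(r)(u,a,s)=(u,\xi(r)^{-1}a,rs).
\]
The open set $G\cX^\circ$ is smooth over $\Aone$, and its fibers are the open $G$-orbits.

For $\tilde h=s^{\langle\chi,\xi\rangle}h\in\tilde E_\chi$ we have
\begin{equation}\label{eq:slice}
\tilde h(1,a,s)=\sum_{\chi'\in\Xi}c_{\chi'}\,\chi'(a)^{-1}s^{\langle\chi-\chi',\xi\rangle},
\end{equation}
where the constants $c_{\chi'}$ depend on $h$ but not on $\xi$. This is regular at $s=0$ for every $\xi$. So $\chi-\chi'$ is nonnegative on $\cV$ whenever $c_{\chi'}\neq0$, and only the term $\chi'=\chi$ survives at $s=0$. It follows that the stabilizer of $(1,1,0)$ is $H_0=\ker(P^-\to A)$, where $P^-$ is opposite to $P$.

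Say that a loop $y\in\cX_s(K)$ is \emph{bounded by} $\theta\in\Lambda_A$ if, for all $\chi$, the functions in $\tilde E_\chi$ have poles of order at most $\langle\chi,\theta\rangle$ along $y$. It has \emph{type} $\theta$ if these orders are attained. By \eqref{eq:slice}, the loop
\[
y_\eta(s)=(1,t^\eta,s)
\]
has type $\eta$ provided that $\eta\in\cV$ or $s=0$.

\subsection{Quasimaps and their slices.}
Let $\cZ$ be the ind-stack which classifies a point $s\in\Aone$, a $G$-torsor on $\Pone$, and a section over $\Pone\setminus0$ of the associated bundle with fiber $\cX_s$, generically in the open orbit. Restricting to the punctured disc at $0$ gives a loop, defined up to $G(O)$. Let $\cZ^{\le\theta}$ be the algebraic stack on which the loop is bounded by $\theta$. Let $Z_s$ be the fiber of $\cZ$ over $s$. Let $Z_s^\theta\subset Z_s$ be the locus where the loop has type $\theta$ and the section lies in the open orbit over all of $\Pone\setminus0$. It is open in $Z_s\cap\cZ^{\le\theta}$.

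The stack $Z=Z_1$ does not depend on $\xi$. It is stratified by the substacks $Z^\theta=Z_1^\theta$ with $\theta\in\Lambda_A\cap\cV$. Let $\IC^\theta$ be the intersection complex of the closure of $Z^\theta$. The stratum $Z^0=\Bun_H$ is smooth and closed, and we write $\delta=\IC^0$.

A point $k\in\Gr_G$ modifies a quasimap with loop $y$ to one with loop $k^{-1}y$. Integration against $\IC_V$ defines the Hecke functors $\F\mapsto V*\F$. They commute with $\psi$, since locally they are composed of an external product and a proper direct image. We need the following result. (In \cite{GN} the pole may move. On $\Pone$ this makes no difference.)

\begin{theorem}[{\cite[Theorems 1.2.1, 1.2.2 and Section 7.3]{GN}}]\label{thm:GN}
There is a reductive subgroup $\Gd_{GN}\subset\Gd$ whose irreducible representations are indexed by a subset $\cC\subset\bar\Lambda\cap\cV$, with $0$ indexing the trivial one, such that the following holds. For every $V$, the complex $V*\delta$ is a direct sum of shifts of the $\IC^\theta$ with $\theta\in\cC$. The total multiplicity of $\IC^\theta$ is the multiplicity in $V$ of the corresponding representation of $\Gd_{GN}$.
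\end{theorem}

For $\eta\le\theta$, let $Y_\eta^\theta$ be the scheme of pairs $(s,y)$, where $y\in\cX_s(\CC[t^{\pm1}])$ is bounded by $\theta$ at $t=0$, and its expansion at $t=\infty$ has the form
\[
y=(u,t^\eta a,s),\qquad u\in U(\CC[[t^{-1}]]),\quad a\in A(\CC[[t^{-1}]]),\quad u(\infty)=a(\infty)=1 .
\]
Each function on $\cX$ gives a Laurent polynomial whose degrees are bounded on both sides. So $Y^\theta_\eta$ is affine of finite type. Its ring of functions is generated by $s$ and the Taylor coefficients of $\log u$ and $\log a$. If $y$ is bounded by $\eta$, then $b_\chi(y)=t^{-\langle\chi,\eta\rangle}$, and the ratios $\zeta b/b$ are polynomials in $t$ which vanish at infinity. Thus
\begin{equation}\label{eq:point}
\text{a point of $Y_\eta^\theta$ which is bounded by $\eta$ is of the form }y_\eta(s).
\end{equation}

\begin{proposition}\label{prop:slice}
Let $s_0\in\{0,1\}$, $\eta\le\theta$ and $z\in Z^\eta_{s_0}$. There are a pointed scheme $(M,m)$ and smooth maps over $\Aone$
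\[
(\cZ^{\le\theta},z)\longleftarrow(M,m)\xrightarrow{\ \pi\ }\big(Y^\theta_\eta,y_\eta(s_0)\big),
\]
such that the two loops attached to a point of $M$ agree up to $G(O)$. The preimage of $Z_{s_0}^\eta$ is the fiber of $\pi$ over $y_\eta(s_0)$.
\end{proposition}

The proof is in Appendix \ref{app}. Let $\theta\in\cC$, and let $\psi\IC^\theta$ be the nearby cycles of the pullback of $\IC^\theta$ to $Z\times\Gm\subset\cZ$. By the proposition, the strata $Z^\eta$ and $Z_0^\eta$ are smooth, and the complexes $\IC^\theta$ and $\psi\IC^\theta$ have locally constant cohomology along them. Up to a shift by the dimension $d(z)$ of the stratum at $z$, their stalks at $z$ depend only on $\eta$. For $\eta\in\bar\Lambda$ put
\[
p_\theta(\eta)=v^{d(z)}[\IC^\theta_z]\quad(\eta\in\cV,\ z\in Z^\eta),\qquad
g^\xi_\theta(\eta)=v^{d(z)}[(\psi\IC^\theta)_z]\quad(z\in Z_0^\eta).
\]
Both vanish unless $\eta\le\theta$. Both equal $1$ for $\eta=\theta$, because $Y^\theta_\theta=\Aone$. The stalks of $\IC^\theta$ on a smaller stratum lie in degrees less than $-d(z)$, and their weights do not exceed their degrees. Hence
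\begin{equation}\label{eq:bound}
p_\theta(\eta)\in v^{-1}\ZZ[v^{-1}]\qquad\text{for }\eta\neq\theta .
\end{equation}

\subsection{Nearby cycles preserve stalks.}

\begin{theorem}\label{thm:stalk}
Let $\eta\in\bar\Lambda$. Suppose that $\eta=\bar\lambda$ for a dominant $\lambda$, or that $\eta=\xi$. Then $g_\theta^\xi(\eta)=p_\theta(\eta)$.
\end{theorem}

\begin{proof}
We may assume that $\eta\le\theta$. Write $\eta=c\xi+\bar\lambda$ with $c\in\{0,1\}$ and $\lambda$ dominant. Consider the twisted loop rotation
\[
y(t)\longmapsto\mathsf d(r^c)\,\lambda(r)^{-1}\,y(rt),\qquad r\in\Gm .
\]
It preserves types, and it sends $(u,t^\eta a,s)$ to
\[
\big(\lambda(r)^{-1}u(rt)\lambda(r),\ t^\eta a(rt),\ r^cs\big).
\]
So it acts on $Y=Y^\theta_\eta$. For $n\geq1$, the coefficient of $t^{-n}$ in $\log a$ is multiplied by $r^{-n}$. The coefficient of $t^{-n}$ in the $\alpha$-component of $\log u$ is multiplied by $r^{-n-\langle\alpha,\lambda\rangle}$. Thus $Y$ is as in Lemma \ref{lem:hyp}, with $e(s)=y_\eta(s)$.

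Let $\F$ be the intersection complex of the closure of the locus of type $\theta$ in $Y\setminus s^{-1}(0)$, normalized to be perverse of weight zero on the fibers. Proposition \ref{prop:slice} gives
\[
g^\xi_\theta(\eta)=[(\psi\F)_{e(0)}],\qquad p_\theta(\eta)=[\F_{e(1)}].
\]
By Lemma \ref{lem:hyp}, the first class equals $[\psi(e^*\F)]$. Choose $n>0$ and $\mu\in\Lambda$ with $\bar\mu=n\xi$. The action $\mathsf d(r^n)\mu(r)$ preserves $Y$ and $\F$, and sends $e(1)$ to $e(r^n)$. Hence $e^*\F$ becomes constant on a finite cover, and $[\psi(e^*\F)]=[\F_{e(1)}]$.
\end{proof}

\subsection{Hecke functors on the special fiber.}
Consider the torus
\[
\check A^+=\big\{(a\cdot2\rho_L(z)^{-1},z):a\in\check A,\ z\in\Gm\big\}\subset\Gd^+ .
\]
Its character ring is $\ZZ[v^{\pm1}][\bar\Lambda]$. The character of a representation $V$ of $\Gd$ restricts to
\[
\ch V=\sum_{\mu\in\Lambda}\dim V(\mu)\,v^{-\langle2\rho_L,\mu\rangle}e^{\bar\mu}.
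\]
For $\theta\in\cC$, the complex $V*\IC^\theta$ is a shifted summand of some $V'*\delta$. So it is a sum of complexes $\IC^{\theta'}[-k]$ with $\theta'\in\cC$. Let $m^V_{\theta\theta'}(v)$ be the generating function in $k$ of their multiplicities. Form the series $g^\xi_\theta=\sum_\eta g^\xi_\theta(\eta)e^\eta$.

\begin{proposition}\label{prop:hecke}
We have $\ch V\cdot g_\theta^\xi=\sum_{\theta'}m^V_{\theta\theta'}(v)\,g^\xi_{\theta'}$.
\end{proposition}

\begin{proof}
For $\kappa\in\Lambda$, let $z_\kappa\in Z_0^{\bar\kappa}$ be the modification of the constant quasimap $(1,1,0)$ by $t^{-\kappa}$. We compute the stalk at $z_\kappa$ of $\psi(V*\IC^\theta)\simeq V*\psi\IC^\theta$ in two ways. The complex $V*\IC^\theta$ is pure of weight zero. So the first description gives the coefficient of $e^{\bar\kappa}$ on the right hand side.

The stack $Z_0^{\eta}$ classifies $P^-$-torsors whose induced $A$-torsor is identified with a fixed one. Riemann--Roch for the associated bundle with fiber $\operatorname{Lie}H_0$ gives
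\[
d(z_\kappa)=\langle2\rho-2\rho_L,\kappa\rangle-\dim H_0 .
\]
Let $U_B^-\subset H_0$ be the unipotent radical of the opposite Borel subgroup. Stratify $\Gr_G$ by the orbits $T^\mu=U_B^-(K)t^\mu$. The modifications of $z_\kappa$ by points of $T^\mu$ lie in the component of $Z_0^{\bar\kappa-\bar\mu}$ through $z_{\kappa-\mu}$. Since $T^\mu$ is an increasing union of affine spaces, the cohomology sheaves of $\psi\IC^\theta$ pull back to constant variations on it. By \cite{MV}, the complex $R\Gamma_c(T^\mu,\IC_V)$ is pure, lies in degree $-\langle2\rho,\mu\rangle$, and has dimension $\dim V(\mu)$. So $T^\mu$ contributes
\[
\dim V(\mu)\,v^{-\langle2\rho,\mu\rangle+d(z_\kappa)-d(z_{\kappa-\mu})}\,g_\theta^\xi(\bar\kappa-\bar\mu).
\]
The exponent is $-\langle2\rho_L,\mu\rangle$. Summing over $\mu$ gives the coefficient on the left hand side.
\end{proof}

\section{Proof of the main results}

\subsection{From the algebra to intersection complexes.}
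Let $R(\sS)$ be the representation ring of $\sS$.

\begin{proposition}\label{prop:compare}
The irreducible representations of $\sS$ can be labelled as $v^kP_\theta$, with $k\in\ZZ$ and $\theta\in\cC$, so that $P_0$ is trivial and
\[
[V]\cdot[P_\theta]=\sum_{\theta'}m^V_{\theta\theta'}(v)\,[P_{\theta'}]\qquad\text{in }R(\sS).
\]
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the category of direct summands of the $\Gd^+$-equivariant $\sA$-modules $V\otimes\sA$, where $V$ is a representation of $\Gd^+$. Its Hom spaces are finite-dimensional. Reduction modulo $\mathfrak m$ is a full functor from $\mathcal M$ to representations of $\sS$. An endomorphism of $V\otimes\sA$ has determinant in $\kk$, so it is invertible if its reduction is. Thus the indecomposable objects of $\mathcal M$ correspond to the irreducible representations $P$ of $\sS$, and we use the same letter for both.

An element of $D^k(V)$ gives a morphism $V*\delta\to\delta[k]$, by pullback to the Hecke stack of $H$. Under this construction \eqref{eq:product} becomes composition. We get a functor $\Theta$ from $\mathcal M$ to complexes on $Z$, which commutes with the action of representations of $\Gd$, sends $\sA$ to $\delta$, and turns $v$ into $[-1]$. Call the morphisms in its image \emph{local}. For every $P$, some $V\otimes P$ has $\sA$ as a summand. Hence $\Theta(P)\neq0$.

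The stalk of $V*\delta$ at a quasimap with loop $y$ is, up to a fixed shift, the cohomology of $\IC_V$ on $\{k\in\Gr_G:k^{-1}y\in X(O)\}$. Local morphisms act on it through the $H$-torsors on the formal disc given by the arcs $k^{-1}y$. So the stalk of $\Theta(P)$ depends only on the type of $y$. Now $\Theta(P)$ is a sum of shifted intersection complexes of components of strata. By descending induction on $\theta$ and Proposition \ref{prop:slice}, all components of $Z^\theta$ occur with the same total multiplicity. Denote it by $c_{P\theta}$.

Next we show that the total multiplicity of $\delta$ in $V*\delta$ equals that of the twists of $\sA$ in $V\otimes\sA$. Let $j\colon Z^0\to Z$ be the inclusion. The first multiplicity is the rank of the map
\begin{equation}\label{eq:form}
j^!(V*\delta)\to j^*(V*\delta)
\end{equation}
on the cohomology of the stalks at a point. The second is the rank of the composition pairing between local morphisms into and out of $V*\delta$. Let $p_1,p_2$ be the projections of the Hecke stack of $H$ to $\Bun_H$, and let $\mathcal K$ be the pullback of $i^*\IC_V$. By adjunction,
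\[
\Hom(V*\delta,\delta[k])=\Hom(\mathcal K,p_1^!\kk[k]),\qquad
\Hom(\delta,V*\delta[k])=\Hom(\mathcal K,p_2^!\kk[k]).
\]
Verdier duality identifies the two groups through $p_1^!\kk\simeq p_2^!\kk$. In both, the local morphisms are the classes pulled back from $H(O)\backslash H(K)/H(O)$. The stalk of the target of \eqref{eq:form} is $H^*(\Gr_H,i^*\IC_V)$, and by Lemma \ref{lem:algebra}\ref{it:parity} local morphisms induce all linear forms on it. By duality they induce all vectors in the stalk of the source. So the two ranks agree.

Apply this to $V^*\otimes V$. Let $n_P$ be the total multiplicity in $V$ of the twists of $P$ by powers of $v$. Using Theorem \ref{thm:GN} for the right hand side, we obtain
\[
\sum_Pn_P^2=\dim\operatorname{End}_{\Gd_{GN}}(V)=\sum_\theta\Big(\sum_Pn_Pc_{P\theta}\Big)^2,
\]
where $P$ runs over irreducible representations up to twist. The vectors $(c_{P\theta})_\theta$ are nonzero and have nonnegative integer entries, and any two $P$ occur in a common $V$. So these vectors are orthonormal, and $P\mapsto\theta$ is a bijection onto $\cC$. The shifts with which $\IC^\theta$ occurs in $V*\delta$ are the same on all components, so $\Theta(P)$ is a single shift of $\IC^\theta$. Define $P_\theta$ by $\Theta(P_\theta)\simeq\IC^\theta$.
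\end{proof}

\subsection{The maximal torus and the Weyl chamber.}
Choose a real weight $\chi_0$ in the interior of the cone spanned by $\Gamma$ such that the \emph{height} $\hgt=\langle\chi_0,\cdot\rangle$ is injective on $\bar\Lambda$. Let $\mathbb K$ be the field of series $\sum c_\eta e^\eta$, with $c_\eta\in\kk(v)$, which have finitely many terms above any given height. The series $g_\theta^\xi$ lies in $\mathbb K$ and has leading term $e^\theta$. By Propositions \ref{prop:hecke} and \ref{prop:compare},
\[
g^\xi\colon R(\sS)\otimes\kk\to\mathbb K,\qquad[P_\theta]\mapsto g^\xi_\theta,
\]
is an injective map of $R(\Gd^+)$-modules, where $R(\Gd^+)$ acts on $\mathbb K$ through restriction to $\check A^+$.

\begin{lemma}\label{lem:torus}
The group $\sS$ is connected. It can be conjugated so that $\check A^+$ is a maximal torus, the cocharacter $(-2\rho_L,1)$ is central, and
\[
g^\xi_\theta=\ch P_\theta\cdot g^\xi_0\qquad\text{for all $\theta$ and $\xi$.}
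\]
\end{lemma}

\begin{proof}
Let $R_0$ be the image of $R(\Gd^+)\otimes\kk$ in $\kk[\check A^+]$. The ring $R(\sS)\otimes\kk=\kk[\sS\git\sS]$ is a finite torsion-free $R_0$-module. So every irreducible component of $\sS\git\sS$ maps onto the image of $\check A^+$ in $\Gd^+\git\Gd^+$. The only semisimple class over the identity is the identity. Hence $\sS\git\sS$ is connected, and so is $\sS$. A maximal torus of $\sS$ has the same image as $\check A^+$, so we may assume that it is $\check A^+$.

Let $\mathcal N$ be the group of automorphisms of $\check A^+$ induced by elements of $W$. It contains the Weyl group $W_\sS$. It preserves $\check A$, and it fixes $(-2\rho_L,1)$ because $\rho_L$ is orthogonal to $\Xi$. So this cocharacter is central in $\sS$.

The fraction field of $R_0$ is $\kk(\check A^+)^{\mathcal N}$, and that of $R(\sS)\otimes\kk$ is $\kk(\check A^+)^{W_\sS}$. By Galois theory there are $a_w\in\mathbb K$ such that
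\[
g^\xi(P)=\sum_{w\in\mathcal N/W_\sS}a_w\cdot w(\ch P)\qquad\text{for all }P .
\]
The weight $\chi_0$ is dominant, and its stabilizer in $W$ acts trivially on $\check A$. So if $\lambda$ is dominant and far from the walls, then $\hgt(\bar\lambda-u\bar\lambda)$ is large for all $u\neq1$ in $\mathcal N$. Let $P_{w,\lambda}$ have extreme weight $w^{-1}\bar\lambda$. Then $w(\ch P_{w,\lambda})$ has leading exponent $\bar\lambda$, while the translates by other cosets are much lower. If $a_w\neq0$ has leading exponent $\kappa_w$, then $g^\xi(P_{w,\lambda})$ has leading exponent $\bar\lambda+\kappa_w$. Were two coefficients nonzero, we would find two irreducible representations with the same leading exponent which are not twists of each other. This is impossible, so there is only one nonzero coefficient.

After conjugating $\sS$, we have $g^\xi(P)=\ch P\cdot g_0^\xi$. So $\ch P_\theta$ has leading term $e^\theta$. For $\theta=\bar\lambda$ as above, this property singles out the coset. The coset is therefore the same for all $\xi$.
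\end{proof}

Put $\sS_0=\sS\cap\Gd$. By the lemma, $\sS$ is the product of $\sS_0$ and the image of $(-2\rho_L,1)$. The group $\sS_0$ is connected, has maximal torus $\check A$, and commutes with $2\rho_L$. For the positive roots defined by $\hgt$, the representation $P_\theta$ has highest weight $\theta$. So $\cC$ is the set of dominant weights of $\sS_0$, and $\ch P_\theta$ does not involve $v$.

\begin{proposition}\label{prop:chamber}
The dominant chamber of $\sS_0$ is $\cV$.
\end{proposition}

\begin{proof}
Put $\Pi=\{\nu\in\bar\Lambda:\nu\geq0\}$. It has finitely many elements of height at most $n$. The series $e^{-\theta}g_\theta^\xi$ and $e^{-\theta}\ch P_\theta$ are power series in the $e^{-\nu}$, $\nu\in\Pi$, with constant term $1$. We write $\equiv_n$ for equality of the coefficients with $\hgt\nu\le n$.

First take $\theta=\bar\lambda$, with $\lambda$ so far from the walls that $\theta-\nu$ is the image of a dominant coweight for all $\nu\in\Pi$ of height at most $n$. By the first case of Theorem \ref{thm:stalk}, the corresponding coefficients of $e^{-\theta}\ch P_\theta\cdot g_0^\xi$ do not depend on $\xi$. As $n$ is arbitrary, the series $g_0=g_0^\xi$ does not depend on $\xi$.

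Now let $\eta\in\bar\Lambda$ lie in the interior of $\cV$. Choosing $\xi=\eta$ and applying the second case of Theorem \ref{thm:stalk}, we see that $p_\theta(\eta)$ is the coefficient of $e^\eta$ in $\ch P_\theta\cdot g_0$. Call $\theta\in\cC$ \emph{$n$-deep} if $\theta-\nu$ lies in the interior of $\cV$ for all $\nu\in\Pi$ of height at most $n$. For such $\theta$, the bound \eqref{eq:bound} shows that the nonconstant coefficients of $e^{-\theta}\ch P_\theta\cdot g_0$ up to height $n$ lie in $v^{-1}\ZZ[v^{-1}]$. The same then holds for the ratio of two such series. But this ratio does not involve $v$. Hence
\begin{equation}\label{eq:stable}
e^{-\theta}\ch P_\theta\equiv_ne^{-\theta'}\ch P_{\theta'}\qquad\text{for all $n$-deep }\theta,\theta' .
\end{equation}

The dominant chamber lies in $\cV$. If it is smaller, then the facet corresponding to some simple root $\gamma$ of $\sS_0$ meets the interior of $\cV$. Let $n=\hgt\gamma$. We can choose an $n$-deep $\theta$ on this facet, and an $n$-deep regular $\theta'$. Then $\theta'-\gamma$ is a weight of $P_{\theta'}$, while $\theta-\gamma$ is not a weight of $P_\theta$. This contradicts \eqref{eq:stable}.
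\end{proof}

\subsection{The roots.}\label{ss:roots}
Here we finish the proof of Theorem \ref{thm:local}.

We first enlarge $G$. Let $T'=H/[H,H]$, and embed $H$ diagonally in $G'=G\times T'$. The variety $G'/H$ is spherical, with the same spherical roots and with Levi subgroup $L\times T'$. Its algebra is $\sA$, on which $\check T'$ acts through the grading by components of $\Gr_H$. This action preserves $\mathfrak m$. So we may take $\sS_0=\sS_0'\cap\Gd$, where $\sS'_0$ is the group attached to $G'$. The two groups have the same root subgroups, and the identity component of $\check A'\cap\Gd$ is $\check A$. It is therefore enough to treat $G'$. Thus we may assume:
\begin{equation}\label{eq:colors}
\text{every $B$-stable divisor in $X$ has a multiple cut out by some $b_\chi$.}
\end{equation}

Let $\sigma\in\Sigma$. By Proposition \ref{prop:chamber}, the group $\sS_0$ has a simple coroot $k\sigma$ with $k>0$. It extends to a homomorphism $SL_2\to\Gd$, so it lies in the root lattice of $G$, and $k$ is an integer. Let $\gamma$ be the corresponding root. Its root space lies in the sum of the $\check{\mathfrak g}_{\beta^\vee}$ over the roots $\beta$ of $G$ such that
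\begin{equation}\label{eq:beta}
\overline{\beta^\vee}=\gamma,\qquad\langle2\rho_L,\beta^\vee\rangle=0,\qquad k\langle\sigma,\beta^\vee\rangle=2 .
\end{equation}
In particular $k\le2$.

The reflection in $\gamma$ is induced by an element of $W$, so it is the orthogonal reflection of $\Xi\otimes\mathbb R$ in $\sigma$. The latter is also induced by the product $n_\sigma$ of the reflections in the associated roots. For $\beta$ as in \eqref{eq:beta}, it follows that $\beta^\vee$ has positive height and $n_\sigma\beta^\vee$ has negative height. So $\beta$ is an inversion of $n_\sigma$, and it belongs to the root system generated by the support of $\sigma$. The simple roots of $L$ outside the support are orthogonal to $\sigma$, and hence to the whole support. We can therefore test \eqref{eq:beta} on the list of spherical roots in \cite[Table 1]{KS}. We use the coordinates and numbering of Bourbaki.

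Suppose that $k=2$, so that $\langle\sigma,\beta^\vee\rangle=1$. If $\sigma$ is a root, then $2\beta^\vee-\sigma^\vee$ vanishes on $\Xi$, because $\gamma$ and $\overline{\sigma^\vee}$ span the same line.
\begin{itemize}
\item For $\sigma=\alpha_1$ in $A_1$, $\alpha_1+\alpha_2$ in $D_2$, $2e_1$ in $D_n$, and $e_1+e_2+e_3$ in $B_3$, all pairings $\langle\sigma,\beta^\vee\rangle$ are even.
\item Let $\sigma$ be the dominant short root of $B_n$, $C_n$, $F_4$ or $G_2$, and let $L$ contain all simple roots of the support orthogonal to $\sigma$. On the support, $2\rho_L$ is respectively
\[
(0,2n-3,\dots,3,1),\qquad(1,-1,2n-4,\dots,4,2),\qquad(0,5,3,1),\qquad\alpha_2 .
\]
It is odd on every coroot which pairs to $1$ with $\sigma$. This contradicts \eqref{eq:beta}.
\item Let $\sigma=e_1$ in $B_n$, with $\alpha_n$ not a root of $L$. On the support $\chi_0=(x,y,\dots,y)$ with $y>0$, and $\langle\chi_0,2\beta^\vee-\sigma^\vee\rangle=\pm2y\neq0$.
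\item Let $\sigma=e_1+e_2$ in $C_n$, with $\alpha_1$ not a root of $L$. On the support $\chi_0=(x,y,0,\dots,0)$ with $x>y$, and $\langle\chi_0,2\beta^\vee-\sigma^\vee\rangle=\pm(x-y)\neq0$.
\item Let $\sigma=\alpha_1+\alpha_2$ in $G_2$. It is not dominant, so $\sigma$ and $\chi_0$ are independent on the support. They cannot both vanish on $2\beta^\vee-\sigma^\vee\neq0$.
\item Let $\sigma=\alpha_1+\dots+\alpha_n$ in $A_n$, $n\geq2$. Then $2\beta^\vee-\sigma^\vee$ agrees with $\pm(\alpha_1^\vee-\alpha_n^\vee)$ on $\Xi$. The minimal parabolic of $\alpha_1$ moves some $B$-stable prime divisor. By \cite[Section 1.4 and Proposition 3.2]{Lu01}, two simple roots can move the same such divisor only if both lie in $\Sigma$, or if they are orthogonal and their sum lies in $\Sigma$. Neither holds for $\alpha_1$ and $\alpha_n$, which have positive scalar product with $\sigma$. By \eqref{eq:colors}, some $\chi\in\Gamma$ satisfies $\langle\chi,\alpha_1^\vee\rangle>0=\langle\chi,\alpha_n^\vee\rangle$.
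\end{itemize}
Each case is contradictory, so $k=1$.

If $\sigma$ is a root, it is short in its support, and $\langle\sigma,\beta^\vee\rangle=2$ forces $\beta=\sigma$. In the remaining three cases, \eqref{eq:beta} leaves the roots $\alpha_1,\alpha_2$ in $D_2$, the roots $e_1\pm e_n$ in $D_n$, and the roots $e_1+e_3,e_2$ in $B_3$. These are the associated roots. So $\sS_0$ has the properties which characterize $\Gd_X$, and Theorem \ref{thm:local} is proved.

\subsection{From the algebra to periods.}\label{ss:periods}
Here we prove Theorem \ref{thm:global}, so the groups are again over $\Fq$. Choose a dense open $C^\circ\subset C\setminus N$ with an \'etale map to $\Aone$. It identifies the formal neighborhoods of all points with the standard disc. Let $\mathcal W$ be the Weil group of $C^\circ$.

Let $\mathsf p\colon\Sht^n_G\to(C^\circ)^n$ be the stack of shtukas $\mathcal E_0\dashrightarrow\dots\dashrightarrow\mathcal E_n={}^\tau\mathcal E_0$ of level $N$. The $n$ modifications define a map $\epsilon$ to $(G(O)\backslash\Gr_G)^n$. Over a bounded part, it exhibits the product of $n$ copies of $\Gr_G\times C^\circ$ as a local model of $\Sht^n_G$. Put
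\[
\mathcal H(V_1,\dots,V_n)=R^0\mathsf p_!\,\epsilon^*(\IC_{V_1}\boxtimes\dots\boxtimes\IC_{V_n}),
\]
taking the colimit over quasi-compact open substacks. We use the following results.
\begin{enumerate}[label=(S\arabic*),ref=(S\arabic*)]
\item\label{S1} These sheaves are functorial in the $V_j$ and independent of the order of the legs. They restrict to $\mathcal H(V_1\otimes\dots\otimes V_n)$ on the diagonal, and they carry partial Frobenius maps \cite[Sections 2--4]{Laf}. They are ind-lisse, and monodromy and partial Frobenius define an action of $\mathcal W^n$ on the fiber $\mathsf H(V_1,\dots,V_n)$ at a geometric point of the diagonal \cite{Xue}.
\item\label{S2} Let $\sR$ be the ring of functions on the scheme of homomorphisms from the abstract group $\mathcal W$ to $\Gd$. Then $\sM=\mathsf H(\kk[\Gd])$ is a $\Gd$-equivariant $\sR$-module, and
\[
\mathsf H(V_1,\dots,V_n)=(\sM\otimes V_1\otimes\dots\otimes V_n)^{\Gd}.
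\]
Here $\mathcal W^n$ acts through the universal homomorphism $\varphi^{u}\colon\mathcal W\to\Gd(\sR)$. This is a formal consequence of \ref{S1}, by a construction of Drinfeld; see \cite{LZ}.
\item\label{S3} The space $\sM^{\Gd}$ consists of the compactly supported functions on $G(F)\backslash G(\mathbb A_F)/K_N$, and $\sR^{\Gd}$ acts on it by the excursion operators. The space $\mathfrak H_\varphi$ is the generalized eigenspace, in the finite-dimensional space of cusp forms, for evaluation at $\varphi$ \cite[Section 11]{Laf}.
\item\label{S4} The map $\iota\colon\Sht_H^n\to\Sht_G^n$ is finite on bounded parts \cite{Bre}, \cite{Yun}.
\end{enumerate}

Let $a_j\in D^{k_j}(V_j)$, with $\sum k_j=0$. The pullback of $\omega^{\boxtimes n}$ to $\Sht^n_H$ is the relative dualizing complex $\omega_{\Sht}$ of $\mathsf p\iota$. By \ref{S4} we can form the composition
\[
\mathsf p_!\,\epsilon^*(\boxtimes\IC_{V_j})\to(\mathsf p\iota)_!\,\iota^*\epsilon^*(\boxtimes\IC_{V_j})\xrightarrow{\boxtimes a_j}(\mathsf p\iota)_!\,\omega_{\Sht}\xrightarrow{\operatorname{tr}}\kk .
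\]
It gives a map of sheaves $\lambda(a_1,\dots,a_n)\colon\mathcal H(V_1,\dots,V_n)\to\kk$ over $\overline{\mathbb F}_q$. We only need $n\le2$. For the unit $1\in D^0(\kk)$, the form $\lambda(1)$ is summation over the groupoid $H(F)\backslash H(\mathbb A_F)/(K_N\cap H(\mathbb A_F))$. So it is a nonzero multiple of $\Per$.

\begin{proposition}\label{prop:cycles}
Let $a_1\in D^k(V_1)$ and $a_2\in D^{-k}(V_2)$. On $\mathsf H(V_1,V_2)=\mathsf H(V_1\otimes V_2)$ we have
\[
\lambda(a_1,a_2)=\lambda(a_1a_2),\qquad
\lambda(a_1,a_2)\circ(\gamma,1)=|\gamma|^{k/2}\lambda(a_1,a_2)\quad\text{for }\gamma\in\mathcal W .
\]
\end{proposition}

\begin{proof}
Over the diagonal, the map $\Sht^2\to\Sht^1$ which forgets $\mathcal E_1$ is a base change of the convolution map, both for $G$ and for $H$. The first formula follows from \eqref{eq:product} and the transitivity of the trace.

Since $\lambda(a_1,a_2)$ is a map to a constant sheaf, it is invariant under geometric monodromy. It remains to show that the first partial Frobenius multiplies it by $q^{-k/2}$. This operator is the pullback along the universal homeomorphism
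\[
\Phi\colon(\mathcal E_0\dashrightarrow\mathcal E_1\dashrightarrow{}^\tau\mathcal E_0)\longmapsto(\mathcal E_1\dashrightarrow{}^\tau\mathcal E_0\dashrightarrow{}^\tau\mathcal E_1),
\]
combined with the Frobenius structure of $\IC_{V_1}$. The map $\Phi$ commutes with $\iota$, and it reverses the order of the legs. The form $\lambda(a_1,a_2)$ does not depend on this order. Indeed, this can be checked away from the diagonal, where the two stacks and the two maps $\boxtimes a_j$ agree. By Lemma \ref{lem:algebra}\ref{it:parity}, the Koszul sign is cancelled by the sign in the commutativity constraint of the Satake category.

By Lemma \ref{lem:algebra}\ref{it:frob}, the morphism $a_1\colon i^*\IC_{V_1}\to\omega[k](k/2)$ respects Frobenius structures. So we need to show that the isomorphism $\Phi^*\omega_{\Sht}\simeq\omega_{\Sht}$, given by the Frobenius structure of the first factor $\omega$, preserves the trace. As $\Phi$ is a universal homeomorphism, some isomorphism does preserve it. The two differ by a locally constant function. We compute this function on the dense open set where both modifications lie in smooth loci. Let $d$ be the dimension of the Schubert cell of the first modification. The Frobenius structure of $\omega=\kk(d)[2d]$ contributes $q^{-d}$, and pullback multiplies the trace by the degree of $\Phi$ on the fibers over the legs. A preimage of $(\mathcal E_1\dashrightarrow\mathcal E_2\dashrightarrow{}^\tau\mathcal E_1)$ is a modification $\mathcal E_0\dashrightarrow\mathcal E_1$ whose Frobenius twist is $\mathcal E_2\dashrightarrow{}^\tau\mathcal E_1$. Thus on these fibers $\Phi$ is a base change of the relative Frobenius of a smooth family of dimension $d$. Its degree is $q^d$, and the function equals $1$.
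\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The forms $\lambda(a)$, for $a\in\Hom_{\Gd}(V,\sA^0)$, are natural in $V$. By \ref{S2} they come from a single linear form on $(\sM\otimes\sA^0)^{\Gd}$. Extend it to a $\Gd^+$-invariant form $\lambda$ on $\sM\otimes\sA$, where $\Gm$ acts trivially on $\sM$. Let $J\subset\sR\otimes\sA$ be the ideal generated by the elements
\[
\big(\varphi^u(\gamma),|\gamma|^{-1/2}\big)\cdot a-a,\qquad\gamma\in\mathcal W,\quad a\in\sA .
\]
The action of $\varphi^u(\gamma)$ on $\sM\otimes V_1$ commutes with $\Gd$. So Proposition \ref{prop:cycles} says that $\lambda$ vanishes on $J\cdot(\sM\otimes\sA)$. By \ref{S3}, we conclude that
\begin{equation}\label{eq:kill}
\Per\circ h=0\qquad\text{for all }h\in\sR^{\Gd}\text{ such that }h\otimes1\in J .
\end{equation}

Put $\varphi^+=(\varphi,|\cdot|^{-1/2})$. The Zariski closure of its image is reductive. The image of the geometric fundamental group is a compact $\ell$-adic Lie group, so it is topologically finitely generated. Hence there are $\gamma_1,\dots,\gamma_n\in\mathcal W$ such that the tuple $x=(\varphi^+(\gamma_j))$ generates a Zariski dense subgroup of the image.

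Let $h_0$ be a conjugation invariant function on $(\Gd^+)^n$ which vanishes on $\sS^n$. Let $h\in\sR^{\Gd}$ be its value on the tuple $(\varphi^u(\gamma_j),|\gamma_j|^{-1/2})$. Choose a finitely generated stable subalgebra $\sA'\subset\sA$ for which all stabilizers are conjugate into $\sS$. Then $h_0$ vanishes on every tuple with a common fixed point in $\Spec\sA'$. By the Nullstellensatz on $(\Gd^+)^n\times\Spec\sA'$, we have $h^r\otimes1\in J$ for some $r$. If $h_0(x)$ were nonzero, $h^r$ would be invertible on $\mathfrak H_\varphi$, and \eqref{eq:kill} would make $\Per$ vanish on $\mathfrak H_\varphi$. So $h_0(x)=0$.

Thus the class of $x$ lies in the closure of the image of $\sS^n\git\sS\to(\Gd^+)^n\git\Gd^+$. This map is finite \cite{Vin}, so the class of $x$ is the image of a tuple $x'\in\sS^n$ with closed $\sS$-orbit. By \cite{Rd}, a tuple has a closed orbit if and only if the algebraic subgroup it generates is reductive. So the $\Gd^+$-orbits of $x$ and $x'$ are both closed, and they coincide. Hence $\varphi^+$ is conjugate into $\sS$.
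\end{proof}

\appendix
\section{On slices of quasimap spaces}\label{app}

This appendix contains the proof of Proposition \ref{prop:slice}. Let $M\to\cZ^{\le\theta}$ be a smooth chart, with a point $m$ over $z$. We may replace $M$ by an \'etale neighborhood of $m$.

\subsection{Construction of the map.}
Let $R$ be the henselization of $M$ at $m$, and let $\mathcal R$ be that of $\Pone\times M$ at $(0,m)$. Let $\mathcal Q$ be the localization of $\mathcal R$ at the prime ideal $\mathfrak m_R\mathcal R$. Call a monic polynomial in $R[t]$ \emph{distinguished} if it reduces to a power of $t$. Let $\mathcal Q_-$ consist of the fractions $g/p$, where $p$ is distinguished and $\deg g<\deg p$. Weierstrass division gives $\mathcal Q=\mathcal R\oplus\mathcal Q_-$. By induction on a central series,
\[
U(\mathcal Q)=U(\mathcal R)\cdot\exp(\mathfrak u\otimes\mathcal Q_-).
\]
By Weierstrass preparation, each unit of $\mathcal Q$ is the product of a unit of $\mathcal R$, a power of $t$, and a ratio of distinguished polynomials of the same degree.

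Trivialize the universal $G$-torsor over $\mathcal R$. The universal section becomes a point $x\in\cX(\mathcal R[t^{-1}])$. After translating by a general element of $G$, the function $b_\chi(x)$ has a pole of order exactly $\langle\chi,\eta\rangle$ at $m$, for all $\chi$. Then $x\in\cX^\circ(\mathcal Q)$. Its $A$-coordinate factors as $a_+t^\eta a_-$, where $a_+\in A(\mathcal R)$ and the coordinates of $a_-$ are ratios as above. Lift $a_+$ to $T(\mathcal R)$ and use the lift to change the trivialization. Then do the same with the factor in $U(\mathcal R)$ of the new $U$-coordinate. We arrive at
\[
x=(u_-,t^\eta a_-,s),\qquad u_-\in\exp(\mathfrak u\otimes\mathcal Q_-).
\]
For $h\in\tilde E_\chi$, the element $t^{\langle\chi,\theta\rangle}h(x)$ lies in $\mathcal R$. It is also a quotient of a polynomial by a distinguished polynomial. By uniqueness of division it lies in $R[t]$. So $x$ is an $R$-point of $Y^\theta_\eta$. After shrinking $M$, it defines a map $\pi\colon M\to Y^\theta_\eta$ which preserves loops up to $G(O)$.

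By \eqref{eq:point}, we have $\pi(m)=y_\eta(s_0)$, and the fiber of $\pi$ over this point is the preimage of $Z_{s_0}\cap\cZ^{\le\eta}$. Near $m$ this is the preimage of $Z^\eta_{s_0}$.

\subsection{Smoothness of the map.}
Let $R'\to R''$ be a small extension of local Artinian $\CC$-algebras, with kernel $I$. Let $m''\in M(R'')$ be a deformation of $m$, and let $y'\in Y^\theta_\eta(R')$ lift $\pi(m'')$. We must lift $m''$ to a point which maps to $y'$.

We first lift the quasimap. The curve $\Pone\setminus0$ is affine, so the $G$-torsor on it lifts to $R'$. The section takes values in $G\cX^\circ$, which is smooth over $\Aone$. So it lifts too, with the value of $s$ prescribed by $y'$. Lift the trivialization on the punctured disc. The resulting loop differs from $y'$ by an $I$-valued tangent vector to the open orbit. Since $\mathfrak g(K)$ maps onto the space of such vectors, we can change the trivialization so that the loop equals $y'$. Beauville--Laszlo gluing with the trivial torsor on the disc gives a point of $\cZ^{\le\theta}(R')$. As the chart is smooth, this point comes from some $m'\in M(R')$ lifting $m''$.

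We have $\pi(m')=gy'$ for some $g\in1+\mathfrak g(O)\otimes I$. Compare the two points in the coordinates $(u,t^{-\eta}a)$, which are Laurent polynomials in $t$ since $R'$ is Artinian. Both points lie in $Y^\theta_\eta$, so their difference involves only negative powers of $t$. On the other hand, the difference lies in $\mathfrak g(O)\cdot y_\eta(s_0)\otimes I$. An infinitesimal $G(O)$-translate of $y_\eta(s_0)$ is bounded by $\eta$, so the functions $t^{\langle\chi,\eta\rangle}b_\chi$ and $\zeta b/b$ are regular along it. Hence the difference involves only nonnegative powers of $t$. It is therefore zero, so that $\pi(m')=y'$, and $\pi$ is smooth at $m$.\qed

\end{document}
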